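# Optimal Quantum Strong Coin Flipping in Polynomially Many Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many rounds of quantum communication two mistrustful parties need to flip a coin with the best possible security. Kitaev showed that one of them can always force an outcome with probability at least $1/\sqrt2$. The known protocols that come within $\varepsilon$ of this bound call a weak coin flip of bias $O(\varepsilon)$, and therefore need $\exp(\Omega(1/\sqrt\varepsilon))$ rounds. We show that $\mathrm{poly}(1/\varepsilon)$ rounds and $O(\log(1/\varepsilon))$ qubits suffice. More generally, we prove this for every optimal trade-off between the four cheating probabilities that satisfies a strict feasibility assumption. The assumption cannot be dropped. Our protocols come from point games in four dimensions, whose lossless moves are described by a time-varying linear inequality. Strict feasibility allows us to mollify this problem at no cost in security.

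**Index Terms.** Quantum coin flipping, round complexity, point games, time-varying semidefinite programs, mollifiers, operator concave functions.

## 1 Introduction

We study quantum protocols for *strong coin flipping*. Alice and Bob start in a product state and exchange quantum messages, one per round. At the end, each outputs $0$, $1$, or "abort". If both are honest, they never abort and they output the same bit, which is $0$ with a prescribed probability $p$.

For $j\in\{0,1\}$, let $x_j$ be the largest probability with which a dishonest Bob of unlimited power can make an honest Alice output $j$. Define $y_j$ in the same way with the roles exchanged. Kitaev proved that $x_0y_0\ge p$ and $x_1y_1\ge 1-p$; see [5]. The best conceivable guarantees therefore lie on the hypersurface
$$\mathcal K:=\{(x,y)\in\mathbb R_+^2\times\mathbb R_+^2 \mid x_0y_0+x_1y_1=1\}.$$
The central case is the point whose four coordinates equal $1/\sqrt2$. It can be approached arbitrarily closely [8]. We ask whether it can be approached efficiently.

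**Definition 1.** A point of $\mathcal K$ is *strictly feasible* if all four of its coordinates lie in $(0,1)$.

**Theorem 1.** *Let $(\bar x,\bar y)\in\mathcal K$ be strictly feasible. There is a constant $C$ such that for every $\varepsilon\in(0,\frac12)$, some protocol with at most $\varepsilon^{-C}$ rounds and $C\log(1/\varepsilon)$ qubits satisfies*
$$p=\bar x_0\bar y_0,\qquad x_j\le\bar x_j+\varepsilon,\qquad y_j\le \bar y_j+\varepsilon\qquad(j=0,1).$$
*In particular, a fair coin can be flipped in $\mathrm{poly}(1/\varepsilon)$ rounds so that neither party can force either outcome with probability above $1/\sqrt2+\varepsilon$.*

**Example 1.** The point $x=(\frac12,1)$, $y=(1,\frac12)$ lies on $\mathcal K$ but is not strictly feasible. Approaching it is the task of *weak* coin flipping, for which Miller [10] proved that $\exp(\Omega(1/\sqrt\varepsilon))$ rounds are necessary. Theorem 1 is therefore false without its assumption.

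The reason for this contrast is geometric. Weak coin flipping is analyzed through horizontal and vertical moves in a plane, and neither direction is tangent to the line of optimal points. When all four cheating probabilities are tracked, each party can move along a line *inside* $\mathcal K$. A strictly feasible point can then be replaced by a smooth distribution of nearby optimal points without any loss. We show that producing such a distribution to accuracy $\varepsilon$ has polynomial cost.

### 1.1 Related literature

Ambainis [4] and Spekkens and Rudolph [14] achieved cheating probability $3/4$ in a constant number of rounds. Mochon [11] proved that weak coin flipping is possible with any bias $\varepsilon>0$, and Aharonov et al. [2] bounded the number of rounds by $(1/\varepsilon)^{O(1/\varepsilon)}$. Chailloux and Kerenidis [8] used weak coin flipping as a subroutine to approach $1/\sqrt2$. Hänggi and Wullschleger [9] extended this to the whole trade-off.

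The recent paper [15] reduces the cost of weak coin flipping to $\exp(O(1/\sqrt\varepsilon))$ rounds. Combined with [8], this is the best previous bound for our problem that we know of. By [10], no better weak coin flipping subroutine can improve it. In other directions, Nayak, Sikora, and Tunçel [12] showed that a natural family of protocols based on bit commitment cannot attain $1/\sqrt2$. Arora et al. [7] searched numerically for efficient weak coin flips in which a detected cheater pays a penalty.

Our strategy comes from the work of Ahmadi and El Khadir [3] on time-varying semidefinite programs. They use strict feasibility to create room, mollify while preserving the conic constraints, and then pass to polynomials. They also use weak compactness to go from finitely many test constraints to all of them. We follow this plan quantitatively, with band-limited functions in place of polynomials.

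Planar point games, their conversion to protocols, and the catalyst argument of Section 3 are due to Kitaev and Mochon [11]; see also [2]. Lemma 1 is a finite-dimensional form of an interpolation theorem of Ameur [6]. Analytic continuation of point-game constraints appears in the lower bound of [10]. Almost analytic extensions and the two-constants theorem are classical tools.

### 1.2 Organization and contributions of the paper

In Section 2, we define four-dimensional point games and turn them into protocols (Theorem 2). In Section 3, we deduce Theorem 1 from a stability property of approximate dual solutions (Theorem 3). Section 4 proves this property and contains the main new argument. Section 5 gives an application to rolling dice, and Section 6 lists open questions.

### 1.3 Notation

- A *configuration* is a finitely supported nonnegative measure. Its mass is $|\mu|$, the unit mass at $z$ is $[z]$, and $\langle F,\mu\rangle:=\sum_zF(z)\mu(z)$.
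- We write $\mathbf 1:=(1,1)$, $o_0:=((1,0),(1,0))$, and $o_1:=((0,1),(0,1))$.
- Inequalities, products, and scalar functions act on vectors coordinatewise.
- We fix a strictly feasible point $\bar z=(\bar x,\bar y)$ and let $\bar p:=\bar x_0\bar y_0$.
- The letters $C,c$ denote positive constants that depend only on $\bar z$ and may change between occurrences.

## 2 Four-Dimensional Point Games Give Protocols

**Definition 2.** Let $\mu,\nu$ be configurations on $\mathbb R_+^2$ of equal mass, and let $\gamma\ge0$. We write $\mu\to_\gamma\nu$ if there are representations $\mu=\sum_l\beta_l^2[x^l]$ and $\nu=\sum_m\tilde\beta_m^2[\tilde x^m]$, with $\beta,\tilde\beta>0$ and repeated points allowed, and a real matrix $V$ such that
$$V\tilde\beta=\beta,\qquad V^TV\preceq I,\qquad V^TX_jV\preceq\tilde X_j+\gamma I\quad(j=0,1).\tag{1}$$
Here $X_j=\mathrm{diag}(x^l_j)_l$ and $\tilde X_j=\mathrm{diag}(\tilde x^m_j)_m$.

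A pair $(\mu,\nu)$ of configurations on $\mathbb R_+^4$ is an *Alice move with slack $\gamma$* if $\mu(\cdot,y)\to_\gamma\nu(\cdot,y)$ for every $y$. Bob moves are defined symmetrically. When no slack is mentioned, it is zero.

Repeated points can always be removed. Let $U$ send the basis vector of a point $x$ to the normalized restriction of $\beta$ to $\{l\mid x^l=x\}$, and define $\tilde U$ likewise. The projection $UU^T$ commutes with $X_j$, so $U^TV\tilde U$ satisfies (1) for the lists without repetition.

The moves of one party are closed under nonnegative scaling and, by taking direct sums, under addition. In particular, a move may be applied to part of a configuration. We will use three elementary moves.

- *Raise:* $[x]\to[\tilde x]$ if $x\le\tilde x$. Take $V=1$.
- *Merge:* a probability configuration may be replaced by the unit mass at its mean. Take $V=\beta$.
- *Split:* $[\mathbf 1]\to\frac\delta2[\delta\mathbf 1]+(1-\frac\delta2)[2\cdot\mathbf 1]$ for $0<\delta<1$. Take $V=\tilde\beta^T$ and note that $\tilde\beta^T\tilde X_j^{-1}\tilde\beta\le1$.

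**Theorem 2.** *Let $\lambda>0$. Suppose that $n$ moves with slack $\gamma$ lead from $p[\lambda o_0]+(1-p)[\lambda o_1]$ to $[x^*,y^*]$. Then there is a protocol with at most $n$ rounds and honest probability $p$ for which*
$$x_j\le(x_j^*+n\gamma)/\lambda,\qquad y_j\le(y^*_j+n\gamma)/\lambda.$$
*If the moves involve at most $D$ values of $x$ and of $y$, the protocol uses $O(\log D)$ qubits.*

*Proof.* Associate with a configuration $\mu$ the state
$$|\mu\rangle=\sum_{x,y}\sqrt{\mu(x,y)}\;|x\rangle_A|x,y\rangle_M|y\rangle_B,$$
where $A,B$ are private registers and $M$ is the message. The protocol starts in the product state of $[x^*,y^*]$ and undoes the moves in reverse order.

Let $(\mu,\nu)$ be an Alice move, with matrices $V_y$ as in (1), taken without repetitions and padded with zeros. Holding $M$, Alice performs a two-outcome measurement whose accepting Kraus operator is the contraction
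$$W=\sum_{y,x,\tilde x}V_y(x,\tilde x)\,|x\rangle\langle\tilde x|_A\otimes|x,y\rangle\langle\tilde x,y|_M.$$
She aborts on the other outcome. Since $W|\nu\rangle=|\mu\rangle$, this never happens in an honest run. Bob undoes his moves in the same way. At the end, each party measures its private register, outputs $j$ on seeing its half of $\lambda o_j$, and aborts otherwise. The honest outputs are as required.

Let $\hat X_j=\sum_xx_j|x\rangle\langle x|_A$. The operator $W$ vanishes on the orthogonal complement of the vectors $|x\rangle|x,y\rangle$, whose span is invariant under $\hat X_j$. Hence (1) gives $W^T\hat X_jW\preceq\hat X_j+\gamma I$.

Consider the expectation of $\hat X_j$ in Alice's subnormalized state on the branch where she has not aborted. It starts at $x_j^*$. No action of Bob changes it, and each action of Alice increases it by at most $\gamma$. At the end it is at least $\lambda$ times the probability that she outputs $j$. The bound on $y_j$ is symmetric. ∎

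**Remark 1.** On a fixed finite set of points, finding such a sequence of moves is a semidefinite program. Indeed, with $Z=\mathrm{diag}(\sqrt\mu)\,V\,\mathrm{diag}(\sqrt\nu)$, condition (1) says that $Z$ has row sums $\mu$ and that
$$\begin{pmatrix}\mathrm{diag}(\mu)&G^{1/2}Z\\Z^TG^{1/2}&\tilde G\,\mathrm{diag}(\nu)\end{pmatrix}\succeq0$$
for $(G,\tilde G)=(I,I)$ and $(X_j,\tilde X_j+\gamma I)$, $j=0,1$. The games constructed below use $\mathrm{poly}(1/\varepsilon)$ points.

## 3 The Primal Approach: Constructing a Short Point Game

The obstructions to a short point game are functions that no move decreases by much.

**Definition 3.** A Borel function $F:\mathbb R_+^4\to[0,1]$ is *$\eta$-monotone* if $\langle F,\nu-\mu\rangle\ge-\eta|\mu|$ for every move $(\mu,\nu)$. It is a *step function* if it is constant on each cell of a finite partition into products of intervals.

**Theorem 3.** *There is a constant $C_0$ such that for all sufficiently small $\delta>0$, every $\delta^{C_0}$-monotone step function $F$ satisfies*
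$$F(e^\delta\bar z)\ \ge\ \bar p\,F(e^{-2\delta}o_0)+(1-\bar p)F(e^{-2\delta}o_1)-\delta^8.$$

We prove this in Section 4. We first show that it implies the main result.

*Proof of Theorem 1.* Fix a small $\delta$ and set
$$N=\delta^{-C_0},\qquad J=\lceil N\delta^{-7}\rceil,\qquad n=2J+11,\qquad\gamma=\delta/n.$$

*Step 1: Rounding.* The nondecreasing map
$$\Pi(t):=\delta+\gamma\Big\lfloor\frac{t}{\gamma(1+\delta t)}\Big\rfloor$$
sends $\mathbb R_+$ into a grid $\mathcal G\subset[\delta,2/\delta]$ of size $\mathrm{poly}(1/\delta)$. Applied to all coordinates, it turns a move into a move with slack $\gamma$. To see this, recall that for $X\succeq0$,
$$v^TX(I+\delta X)^{-1}v=\min\{v_1^TXv_1+|v_2|^2/\delta\mid v_1+v_2=v\}.$$
Applying $V$ to an optimal decomposition for $\tilde X_j$ shows that the map $t\mapsto t/(1+\delta t)$ preserves (1) with zero slack. Adding $\delta$ preserves it because $V^TV\preceq I$. Rounding down costs at most $\gamma$.

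*Step 2: Separation.* Let $f=\Pi(e^\delta\bar z)$ and
$$S=\bar p\,[\Pi(e^{-2\delta}o_0)]+(1-\bar p)[\Pi(e^{-2\delta}o_1)].$$
Let $\mathcal M\subset\mathbb R^{\mathcal G^4}$ consist of all sums $(\nu_A-\mu_A)+(\nu_B-\mu_B)$, where the two pairs are the images under $\Pi$ of an Alice move and a Bob move of mass at most $N$. This set is convex and contains $0$. We claim that
$$[f]-S=(\nu_A-\mu_A)+(\nu_B-\mu_B)+r,\qquad\|r\|_1\le\delta^7,\tag{2}$$
for some such pairs.

Suppose not. All the vectors involved have total mass zero, so separation gives $F:\mathcal G^4\to[0,1]$ with
$$\langle F,m\rangle\ge\langle F,[f]-S\rangle+\delta^7/2\qquad\text{for all }m\in\mathcal M.$$
The right side is at least $-1$, so $F\circ\Pi$ is a $(1/N)$-monotone step function. Taking $m=0$ gives $\langle F,[f]-S\rangle\le-\delta^7/2$, which contradicts Theorem 3.

*Step 3: Scheduling.* Start from $\bar p[\lambda o_0]+(1-\bar p)[\lambda o_1]$ with $\lambda=1-3\delta\le\Pi(e^{-2\delta})$. Two raises produce $(1-\delta^4)S+\delta^4[\mathbf 1,\mathbf 1]$. Two splits then put mass $\delta^6/4$ at $(\delta\mathbf 1,\delta\mathbf 1)$, which lies below every grid point.

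Write $r=r^+-r^-$ and $\tau=(1-\delta^4)/J$. The configuration $(1-\delta^4)r^++\tau(\mu_A+\mu_B)$ has mass at most $3\delta^7\le\delta^6/4$. After two more raises, our configuration therefore dominates
$$(1-\delta^4)(S+r^+)+\tau(\mu_A+\mu_B).$$

Now apply the moves $\tau\mu_A\to\tau\nu_A$ and $\tau\mu_B\to\tau\nu_B$. By (2), their net effect is to replace $\tau(S+r^+)$ by $\tau([f]+r^-)$. The catalyst $\tau(\mu_A+\mu_B)$ is restored, so we can do this $J$ times. We obtain $(1-\delta^4)[f]$ plus a remainder of mass $\delta^4$ whose coordinates are at most $\Gamma:=2/\delta$.

Write $f=(f^x,f^y)$. In two moves, raise the remainder to $(\Gamma\mathbf 1,\Gamma\mathbf 1)$ and raise mass $\delta^2$ from $f$ to $(f^x,\Gamma\mathbf 1)$. Merging these two points gives $x\le f^x+2\delta\mathbf 1$. Raise both remaining points to $x=f^x+2\delta\mathbf 1$ and merge them, which gives $y\le f^y+4\delta\mathbf 1$.

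We have reached, in $n$ moves, a single point whose coordinates exceed those of $\bar z$ by at most $7\delta$. Theorem 2 completes the proof when $\delta$ is a small constant multiple of $\varepsilon$. ∎

## 4 The Dual Approach: Stability of Monotone Functions

To prove Theorem 3, we connect points of $\mathcal K$ to the two outcomes by curves. For $\alpha=(a,b)\in(0,1)^2$, define $z_\alpha(p)=(x_\alpha(p),y_\alpha(p))$ by
$$x_\alpha(p)=\big(1-a(1-p),\ 1-bp\big),\qquad y_\alpha(p)=\Big(\frac p{1-a(1-p)},\ \frac{1-p}{1-bp}\Big).$$
For $p\in[0,1]$ this point lies on $\mathcal K$ and has $x_0y_0=p$. Moreover, $z_\alpha(1)\ge o_0$ and $z_\alpha(0)\ge o_1$. We will show that a mollified $\eta$-monotone function is concave along these curves on average over $\alpha$, up to a very small error.

### 4.1 Lossless moves are given by a time-varying inequality

For $t\in(0,1)$, let
$$k_t(p):=\frac{p(1-p)}{tp+(1-t)(1-p)},$$
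and let $k_0(p)=p$ and $k_1(p)=1-p$. These functions map $[0,1]$ to $[0,1]$.

**Lemma 1.** *Let $\mu,\nu$ be configurations on $[0,1]$ of equal mass such that*
$$\langle k_t,\nu-\mu\rangle\ge0\qquad\forall t\in[0,1].\tag{3}$$
*Then for every $y>0$, their images under $p\mapsto(p/y_0,(1-p)/y_1)$ satisfy $\mu\to_0\nu$.*

*Proof.* Let $P,\tilde P$ be the diagonal matrices of the support points of $\mu,\nu$, and let $\beta,\tilde\beta$ be the square roots of their weights. It suffices to find $V$ with $V\tilde\beta=\beta$, $V^TPV\preceq\tilde P$, and $V^T(I-P)V\preceq I-\tilde P$.

The pairs $(V^TPV+S_0,\,V^T(I-P)V+S_1)$ with $V\tilde\beta=\beta$ and $S_0,S_1\succeq0$ form a closed convex set. Suppose that it misses $(\tilde P,I-\tilde P)$. Separate, and minimize over each row of $V$. This gives $Q_0,Q_1\succeq0$ with
$$\mathrm{Tr}(Q_0\tilde P)+\mathrm{Tr}(Q_1(I-\tilde P))<\langle g,\mu\rangle,\qquad g(p):=\min_{v^T\tilde\beta=1}v^T(pQ_0+(1-p)Q_1)v.$$
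After a small perturbation, $Q_0,Q_1\succ0$. Testing $g$ on multiples of basis vectors shows that the left side is at least $\langle g,\nu\rangle$. This contradicts (3) if $g$ is a nonnegative combination of the $k_t$.

To check that it is, put $s=p/(1-p)$. We have $1/g=\tilde\beta^T(pQ_0+(1-p)Q_1)^{-1}\tilde\beta$. Diagonalizing $Q_0,Q_1$ by a congruence gives
$$\frac pg=\sum_l\frac{c_ls}{t_ls+1-t_l},\qquad c_l>0,$$
with distinct $t_l\in(0,1)$. This function of $s$ has positive derivative away from its poles and a positive limit at infinity. Its zeros are thus $0$ and one point between each two consecutive poles. Hence $g/p$ is a positive constant plus positive multiples of functions $1/(s+r)$ with $r\ge0$. Since $k_t/p=1/(ts+1-t)$, the claim follows. ∎

**Lemma 2.** *Let $F$ be an $\eta$-monotone step function with $0<\eta<\frac14$. There are measurable functions $\Phi,\Psi$ on $\mathbb R^2\times[0,1]$ with the following properties.*

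*(a) As $\xi$ varies, $\Phi(\xi,\cdot)$ and $\Psi(\xi,\cdot)$ range over finitely many functions of the form $\int_0^1k_t\,h(t)\,dt$, where $h\in C_c^\infty(0,1)$, $h\ge0$, and $\int h\le4$.*

*(b) If $(x,y)\in\mathcal K$ and $p=x_0y_0\in[\eta,1-\eta]$, then $\Phi(\log x,p)$ and $\Psi(-\log y,p)$ are both within $2\eta$ of $F(x,y)$.*

*Proof.* Fix $y>0$ and let $f(p)=F((p/y_0,(1-p)/y_1),y)$. Let $E\subset(0,1)$ be a finite set containing $\frac12$. By duality, the uniform distance on $E$ from $f$ to the closed cone $\{\int k_t\,d\sigma(t)\mid\sigma\ge0\}$ equals
$$\max\{-\langle f,m\rangle\mid m\in\mathbb R^E,\ \|m\|_1\le1,\ \langle k_t,m\rangle\ge0\ \forall t\in[0,1]\}.$$
For such an $m$, Lemma 1 applies to $\nu=m^+$ and $\mu=m^-+\langle k_0,m\rangle[1]+\langle k_1,m\rangle[0]$. As $f\ge0$, we get $\langle f,m\rangle\ge\langle f,\nu-\mu\rangle\ge-\eta$.

So some measure $\sigma$ gives error at most $\eta$ on $E$. Its mass is at most $4$, since $k_t(\frac12)=\frac12$. The measures on $[0,1]$ of mass at most $4$ form a weakly compact set, and $t\mapsto k_t(p)$ is continuous for $p\in(0,1)$. Hence one measure gives error at most $\eta$ on all of $(0,1)$.

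The map $\sigma\mapsto\int k_t\,d\sigma$ is continuous from this compact set to $C[\eta,1-\eta]$, and densities as in (a) are weakly dense. The image thus has a finite $\eta$-net of the required form. Let $\Psi(-\log y,\cdot)$ be the first element of the net within $2\eta$ of $f$. This choice is measurable because $F$ is a step function. We construct $\Phi$ in the same way from Bob moves. ∎

### 4.2 A strictly feasible point can be smoothed for free

**Definition 4.** A family $\rho=\rho_d$, $d\ge1$, of nonnegative functions on $\mathbb R^2$ with integral at most one is *nearly analytic* if the following holds for some $q,c_1,C_1>0$ independent of $d$. The function $\rho$ extends smoothly to $\{\alpha\in\mathbb C^2\mid|\mathrm{Im}\,\alpha|\le c_1\}$, vanishes unless $\mathrm{Re}\,\alpha\in Q:=[q,1-q]^2$, and satisfies
$$|\rho(\alpha)|\le C_1d\,e^{C_1d|\mathrm{Im}\,\alpha|^2},\qquad|\bar\partial\rho(\alpha)|\le C_1e^{-c_1d}|\mathrm{Im}\,\alpha|^2.\tag{4}$$
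We set $\rho(\alpha)=0$ whenever $\mathrm{Re}\,\alpha\notin Q$.

**Lemma 3.** *There are $p^+,p^-\in(0,1)$ and nearly analytic families $\rho^+,\rho^-$ with $\sum_\pm\int\rho^\pm=1$ and $\sum_\pm p^\pm\int\rho^\pm=\bar p$, such that every $\eta$-monotone function $G$ satisfies*
$$G(\bar z)\ge\sum_\pm\int\rho^\pm(\alpha)\,G(z_\alpha(p^\pm))\,d\alpha-3\eta.$$

*Proof.* Fix a small $r>0$ and an even smooth cutoff $\chi\ge0$ that is supported in $[-r/4,r/4]$ and equals one near $0$. Let $g_d(u)$ be the probability density proportional to $\chi(u)e^{-du^2}$. Define a martingale $0,r_1,r_2,r_3$ as follows.

- The variable $r_1$ has density $g_d$.
- Given $r_1$, the variable $r_2$ has density $\frac12\big(g_d(r_2-r)+g_d(r_2+r)\big)(1+r_1r_2/m_2)$, where $m_2=r^2+\int u^2g_d(u)\,du$.
- Given $r_2$, we have $r_3=\pm2r$ with probability $\frac12(1\pm r_2/(2r))$.

Let $p_l=\bar p+r_l$ and $p^\pm=\bar p\pm2r$. Starting at $\bar z$, walk on $\mathcal K$ by changing $x_0y_0$ to $p_1$ with $y$ fixed, then to $p_2$ with $x$ fixed, and then to $p_3$ with $y$ fixed. Each step is the reverse of a merge. Carathéodory's theorem, applied to the graph of $G$ over the relevant segment, reduces it to a finitely supported one. The endpoint $Z$ therefore satisfies $G(\bar z)\ge\mathbb E\,G(Z)-3\eta$.

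The $x$-part of $Z$ is
$$x=\Big(\bar x_0\frac{p_3}{\bar p}A,\ \ \bar x_1\frac{1-p_3}{1-\bar p}B\Big),\qquad A=\frac{p_1}{p_2},\quad B=\frac{1-p_1}{1-p_2}.$$
Thus $Z=z_\alpha(p_3)$ with $\alpha=\big(\frac{1-x_0}{1-p_3},\frac{1-x_1}{p_3}\big)$. Strict feasibility gives $\bar p<\bar x_0<1$ and $1-\bar p<\bar x_1<1$. For small $r$, the parameter $\alpha$ therefore stays in a compact subset of $(0,1)^2$.

Let $\rho^\pm$ be the density of $\alpha$ on the event $p_3=p^\pm$. Since $|p_1-p_2|\ge r/2$, the map $(r_1,r_2)\mapsto\alpha$ has an analytic inverse, given by $p_2=(1-B)/(A-B)$ and $p_1=Ap_2$. So $\rho^\pm$ is a sum of two terms $\chi_1Re^{-dH}$, with $H=r_1^2+(r_2-r)^2$ or $H=r_1^2+(r_2+r)^2$. Here $\chi_1$ is a fixed smooth cutoff, and $H\ge c$ on the support of $\nabla\chi_1$. The functions $R,H$ are holomorphic on a fixed complex neighborhood of the support of $\chi_1$, where $|R|\le Cd$.

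For real $\alpha,\beta$, extend the cutoff by
$$\chi_1(\alpha+i\beta):=\chi_1(\alpha)+i\beta^T\nabla\chi_1(\alpha)-\tfrac12\beta^T\nabla^2\chi_1(\alpha)\beta.$$
Then $\bar\partial\chi_1=O(|\beta|^2)$, and it vanishes unless $H(\alpha)\ge c$. Since $H$ is real on real points, $\mathrm{Re}\,H(\alpha+i\beta)\ge H(\alpha)-C|\beta|^2$. This proves (4). ∎

### 4.3 Concavity along the curves holds on average

Let $\kappa(\xi)=\delta^{-2}\kappa_1(\xi/\delta)$, where $\kappa_1$ is a fixed smooth probability density supported in $[-1,1]^2$. We mollify $F$ along the scalings that preserve $\mathcal K$:
$$F_\delta(x,y):=\int\kappa(\xi)\,F(e^{-\xi}x,e^{\xi}y)\,d\xi.$$
These scalings map moves to moves, so $F_\delta$ is $\eta$-monotone whenever $F$ is.

Let $(p_*,\rho)$ be either of the pairs $(p^\pm,\rho^\pm)$ from Lemma 3. Put $\omega=\delta^9$ and
$$\Delta g:=g(p_*)-\frac{p_*-\omega}{1-2\omega}\,g(1-\omega)-\frac{1-\omega-p_*}{1-2\omega}\,g(\omega).$$

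**Proposition 1.** *Let $\delta$ be sufficiently small, $0<\eta\le\omega$, and $d\ge1$. Every $\eta$-monotone step function $F$ satisfies*
$$\int\rho(\alpha)\,\Delta(F_\delta\circ z_\alpha)\,d\alpha\ \ge\ -C\delta^{-23}\big(e^{-cd}+e^{Cd}\eta^{c}\big).\tag{5}$$

We will use two standard facts.

- *Two-constants theorem* [13]. Let $D$ be holomorphic on a strip and continuous on its closure, with $|D|\le B$. If $|D|\le\eta B$ on a boundary interval whose harmonic measure from $w$ is at least $c$, then $|D(w)|\le\eta^cB$.
- *Stokes' formula.* Let $D$ be holomorphic and $\varrho$ smooth, with suitable decay. The integrals of $D\varrho$ over two horizontal lines differ by at most $2\iint|D\,\bar\partial\varrho|$, taken over the region between them.

*Proof of Proposition 1.* Take $\Phi,\Psi$ from Lemma 2.

*Step 1: A nonnegative boundary integral.* Use the coordinates
$$s=e^w,\qquad p=\frac s{1+s},\qquad L(w)=(\log p,\log(1-p)),\qquad|\mathrm{Im}\,w|<\pi,$$
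and regard functions of $p$ as functions of $w$. The strip corresponds to $p\in\mathbb C\setminus((-\infty,0]\cup[1,\infty))$. In its upper half,
$$\mathrm{Im}\,L=(\sigma_0,-\sigma_1),\qquad\sigma_0,\sigma_1\ge0,\qquad\sigma_0+\sigma_1=\mathrm{Im}\,w.\tag{6}$$
The principal logarithms of $x_\alpha(p)$ and $y_\alpha(p)$ are holomorphic on the strip and add up to $L$. Their imaginary parts lie coordinatewise between $0$ and $\mathrm{Im}\,L$.

We have $k_t=p/(ts+1-t)$ and $|ts+1-t|\ge\cos(\frac12\mathrm{Im}\,w)(t|s|+1-t)$. The same inequality with $t=\frac12$ bounds $p$. Thus $\Phi,\Psi$ extend holomorphically in $w$, with
$$|\Phi(\xi,w)|,\ |\Psi(\xi,w)|\le C(\pi-|\mathrm{Im}\,w|)^{-2}.\tag{7}$$
By Lemma 2(a), $\Phi/p$ and $\Psi/p$ are also bounded and continuous in $w$ up to the boundary. This last bound depends on $\eta$, and we use it only to justify contour integrals.

Define
$$M(w):=\frac{(p_*-\omega)(1-\omega-p_*)\,p(p-1)}{(p-p_*)(p-\omega)(p-1+\omega)},\qquad I_\pm g:=\mp\frac1{2\pi i}\int_{\mathbb R}(gM)(u\pm i\pi)\,du.$$
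For $p'\in(0,1)$ we have $|p-p'|\ge\sin(\frac12|\mathrm{Im}\,w|)\big(|p|(1-p')+|1-p|p'\big)$. Hence
$$|M(w)|\le C\omega^{-2}\,|\mathrm{Im}\,w|^{-3}\,e^{-|\mathrm{Re}\,w|}/(1+|p|).\tag{8}$$
Suppose that $g=O(1+|p|)$ is holomorphic on the strip and continuous up to the boundary outside finitely many points. The residue theorem then gives
$$\Delta g=I_+g+I_-g.\tag{9}$$

On the upper boundary, $p$ is real, $M$ has the sign of $p$, and $\mathrm{Im}(\Phi/p)\le0$. Therefore
$$\varphi(\xi,u):=-\tfrac1\pi M(u+i\pi)\,\mathrm{Im}\,\Phi(\xi,u+i\pi)\ge0,\qquad\int\varphi(\xi,u)\,du=\Delta\Phi(\xi,\cdot)\le4.\tag{10}$$
Define $\psi$ from $\Psi$ in the same way.

For $K\in L^1(\mathbb R^2)$, let $\Phi_K,\Psi_K,\varphi_K,\psi_K$ denote convolutions with $K$ in the variable $\xi$. Set
$$g_\alpha(w)=\Phi_K(\log x_\alpha(p),w),\qquad\tilde g_\alpha(w)=\Psi_K(-\log y_\alpha(p),w),$$
for now only where the logarithms are real.

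The key property of our curves is that for almost every real $p\notin[0,1]$, exactly one of the vectors $x_\alpha(p)$ and $y_\alpha(p)$ is positive. On the two boundary lines, let $h_\alpha=g_\alpha$ where $x_\alpha>0$, and $h_\alpha=\tilde g_\alpha$ where $y_\alpha>0$. Define
$$\mathcal P(K):=\int\rho\,\Delta g_\alpha\,d\alpha,\qquad\mathcal B(K):=\int\rho\,(I_+h_\alpha+I_-h_\alpha)\,d\alpha.$$
Explicitly,
$$\mathcal B(K)=\int\rho\,\Big(\int_{x_\alpha>0}\varphi_K(\log x_\alpha,u)\,du+\int_{y_\alpha>0}\psi_K(-\log y_\alpha,u)\,du\Big)d\alpha.\tag{11}$$
Both $\mathcal P$ and $\mathcal B$ are continuous linear functionals on $L^1$, by the finiteness in Lemma 2(a). We have $\mathcal B(\kappa)\ge0$, and $\mathcal P(\kappa)$ is within $4\eta$ of the left side of (5). It remains to bound $\mathcal P(\kappa)-\mathcal B(\kappa)$.

*Step 2: Band-limited pieces.* Take a smooth partition of unity consisting of the integer translates of one compactly supported function on $\mathbb R^2$. Applying it to the Fourier transform of $\kappa$ gives $\kappa=\sum_{\theta\in\mathbb Z^2}K_\theta$ in $L^1$. Each $K_\theta$ is entire, and integration by parts gives
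$$|K_\theta(\xi+i\zeta)|\le CA_\theta\,e^{-\theta\cdot\zeta}(1+|\xi|)^{-3},\qquad A_\theta:=(1+\delta|\theta|)^{-6},\tag{12}$$
for $\xi\in\mathbb R^2$ and $\zeta\in[-\pi,\pi]^2$. We will prove that
$$|\mathcal P(K_\theta)-\mathcal B(K_\theta)|\le CA_\theta(1+|\theta|)^3\omega^{-2}\big(e^{-cd}+e^{Cd}\eta^c\big).\tag{13}$$
Since $\sum_\theta A_\theta(1+|\theta|)^3\le C\delta^{-5}$, this implies (5).

From now on, $K=K_\theta$ with $\theta=(\theta_0,\theta_1)$, and $c_2:=c_1/(2\pi)$.

*Step 3: Both frequencies are high.* Suppose that $|\theta_0|,|\theta_1|>c_2d$. We claim that for every real $p$,
$$\Big|\int_{x_\alpha(p)>0}\rho(\alpha)\,K(\log x_\alpha(p)-\xi)\,d\alpha\Big|\le CA_\theta e^{-cd}(1+|\xi|)^{-3}.\tag{14}$$

By the symmetry between the outcomes, assume $p\le\frac12$. The integral vanishes unless $1-p<1/q$, so we may assume that $\log(1-bp)$ is bounded. Substitute $a=(1-e^\zeta)/(1-p)$ with $\zeta\in\mathbb R$. Then move the line of integration to $\mathrm{Im}\,\zeta=\tau\,\mathrm{sgn}\,\theta_0$, for a small constant $\tau>0$.

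Between the two lines, $\mathrm{Re}\,a>0$ forces $|e^\zeta|\le2$. On the support of the integrand we thus have $|\mathrm{Im}\,a|\le C\tau$ and $|da/d\zeta|\le Ce^{\mathrm{Re}\,\zeta}\le C$. Stokes' formula, (4), and (12) now bound the integral by
$$CA_\theta\big(d\,e^{Cd\tau^2-c_2d\tau}+e^{-c_1d}\big)(1+|\xi|)^{-3}.$$
The decay in $\xi$ survives the integration because of the factor $e^{\mathrm{Re}\,\zeta}$. Taking $\tau$ small proves (14).

For real $p\notin[0,1]$, the same bound holds for the integral of $\rho\,K(-\log y_\alpha(p)-\xi)$ over $\{y_\alpha(p)>0\}$. Here $s<0$, and in terms of $v=1/y_\alpha(p)$ we have
$$\alpha=\big(1+s(1-v_0),\ 1+(1-v_1)/s\big),\qquad d\alpha=dv.\tag{15}$$
The integral vanishes unless $q\le|s|\le1/q$, and its support lies in $v\in(0,1)^2$. Put $v=e^\zeta$, so that $d\alpha=e^{\zeta_0+\zeta_1}d\zeta$, and shift $\zeta_0$ exactly as before.

Now write out the convolutions in $\mathcal P$ and in (11), and integrate over $\alpha$ first. Using $0\le\Phi\le4$ on $[0,1]$ and (10), we get $|\mathcal P(K)|+|\mathcal B(K)|\le CA_\theta e^{-cd}$. This proves (13) in this case.

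*Step 4: One frequency is low.* Suppose that $\min(|\theta_0|,|\theta_1|)\le c_2d$. By (12), $g_\alpha$ and $\tilde g_\alpha$ extend to the whole strip and (9) applies to them. Hence
$$\mathcal P(K)-\mathcal B(K)=\sum_\pm\int\rho\,I_\pm(g_\alpha-h_\alpha)\,d\alpha.$$
Complex conjugation exchanges the two terms and replaces $\theta$ by $-\theta$ in (12). It therefore suffices to treat $I_+$. At least one of the following cases holds.

(i) $\theta_0\ge-c_2d$ and $\theta_1\le c_2d$. We then write $g_\alpha-h_\alpha=(g_\alpha-\tilde g_\alpha)1_{y_\alpha>0}$.

(ii) $\theta_0\le c_2d$ and $\theta_1\ge-c_2d$. We then write $g_\alpha-h_\alpha=(g_\alpha-\tilde g_\alpha)-(g_\alpha-\tilde g_\alpha)1_{x_\alpha>0}$.

Let $\ell=\log(1/\eta)$. For real $w$ with $|w|\le\ell-1$ and all real $\xi$, Lemma 2(b) gives
$$|\Phi_K(\xi,w)-\Psi_K(\xi-L(w),w)|\le CA_\theta\eta.\tag{16}$$

We first dispose of the term $I_+(g_\alpha-\tilde g_\alpha)$ in case (ii). Move its contour down to $\mathrm{Im}\,w=\sigma:=1/(1+|\theta|)$. On $0\le\mathrm{Im}\,w\le2\sigma$, both functions are at most $CA_\theta$ in modulus by (6), (7), and (12). By (16) and the two-constants theorem, their difference is at most $CA_\theta\eta^c$ on the part of the contour with $|\mathrm{Re}\,w|\le\ell/2$. On the rest we use the decay in (8). Altogether,
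$$|I_+(g_\alpha-\tilde g_\alpha)|\le CA_\theta(1+|\theta|)^3\omega^{-2}\eta^c.$$

It remains to bound the terms with an indicator. For fixed $w$ on the upper boundary, we change variables from $\alpha$ to a vector $v>0$ as follows.

In case (i), take $v=1/y_\alpha(p)$. Then $\alpha(v,w)$ is given by (15), and the Jacobian is $\mathcal J=1$. Put
$$D_v(w)=\Phi_K(\log v+L(w),w)-\Psi_K(\log v,w).$$

In case (ii), take $v=x_\alpha(p)$. Then
$$\alpha(v,w)=\big((1+s)(1-v_0),\ (1+1/s)(1-v_1)\big),\qquad\mathcal J=-(1+s)^2/s.$$
Put $D_v(w)=\Phi_K(\log v,w)-\Psi_K(\log v-L(w),w)$.

In both cases, the term to be bounded is a constant multiple of
$$\int_{v>0}\int_{\mathrm{Im}\,w=\pi}D_v(w)\,M(w)\,\mathcal J(w)\,\rho(\alpha(v,w))\,dw\,dv.\tag{17}$$
The sign conditions on $\theta$, together with (6), (7), and (12), give
$$|D_v(w)|\le CA_\theta\,e^{c_1d/2}(\pi-\mathrm{Im}\,w)^{-2},\qquad0\le\mathrm{Im}\,w<\pi.\tag{18}$$

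Write $w=u+i(\pi-\tau)$, with $0\le\tau\le\tau_0$ for a small constant $\tau_0$. Let $E_w=\{v>0\mid\mathrm{Re}\,\alpha(v,w)\in Q\}$. We claim that
$$|\mathcal J(w)|\,\mathrm{area}(E_w)\le C,\qquad\text{and}\qquad|\partial_w\alpha|\le C,\quad|\mathrm{Im}\,\alpha|\le C\tau\quad\text{on }E_w.\tag{19}$$
In both cases $s=-e^{u-i\tau}$, $\partial_w\alpha=(s(1-v_0),-(1-v_1)/s)$, and $|\mathrm{Im}\,\alpha|=|\partial_w\alpha|\sin\tau$.

In case (i), the numbers $e^u(1-v_0)\cos\tau$ and $e^{-u}(1-v_1)\cos\tau$ lie in $(0,1)$ for $v\in E_w$. This gives (19).

In case (ii), the numbers $(1-e^u\cos\tau)(1-v_0)$ and $(1-e^{-u}\cos\tau)(1-v_1)$ lie in $[q,1]$. For small $\tau_0$, this forces $v_0<1<v_1$ or $v_1<1<v_0$. The two possibilities are symmetric, so consider the first. It gives $e^u\cos\tau\le1-q$. Hence $u\le0$ and $e^{-u}\cos\tau-1\ge\frac q2e^{-u}$, so $v_1-1\le Ce^u$. Since $|\mathcal J|\le Ce^{-u}$, we again obtain (19).

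Shrink $\tau_0$ so that (19) keeps $\alpha$ inside the domain of (4). Apply Stokes' formula to move the inner integral of (17) to the line $\tau=\tau_0$.

In the area term, the factor $\tau^2$ from (4) cancels the factor $\tau^{-2}$ from (18). By (8) and (19), this term contributes at most $CA_\theta\omega^{-2}e^{-c_1d/2}$.

On the new line, $|\rho|\le Ce^{Cd}$. Apply the two-constants theorem to $D_v$ on $0\le\mathrm{Im}\,w\le\pi-\tau_0/2$, using (16) and (18). It gives $|D_v|\le CA_\theta e^{c_1d/2}\eta^c$ on this line for $|u|\le\ell/2$. For $|u|>\ell/2$, we use (18) and the decay in (8). The new line thus contributes at most $CA_\theta\omega^{-2}e^{Cd}\eta^c$. This proves (13). ∎

*Proof of Theorem 3.* Let $F$ be an $\eta$-monotone step function. Choose $d$ to be a large constant multiple of $\log(1/\delta)$. Then choose $\eta=\delta^{C_0}$ with $C_0\ge9$ large enough that the right side of (5) is at least $-\delta^9$.

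The coordinates $x_0,y_0$ of $z_\alpha(1-\omega)$ are at least $1-\omega\ge e^{-\delta}$. So are the coordinates $x_1,y_1$ of $z_\alpha(\omega)$. Two raises therefore give each of the inequalities
$$F_\delta(z_\alpha(1-\omega))\ge F(e^{-2\delta}o_0)-2\eta,\qquad F_\delta(z_\alpha(\omega))\ge F(e^{-2\delta}o_1)-2\eta,$$
$$F(e^\delta\bar z)\ge F_\delta(\bar z)-2\eta.$$
Apply Lemma 3 to $F_\delta$, and then Proposition 1 to each pair $(p^\pm,\rho^\pm)$. We obtain
$$F(e^\delta\bar z)\ge\frac{\bar p-\omega}{1-2\omega}F(e^{-2\delta}o_0)+\frac{1-\bar p-\omega}{1-2\omega}F(e^{-2\delta}o_1)-7\eta-2\delta^9.$$
Since $\eta\le\omega=\delta^9$ and $0\le F\le1$, the theorem follows for small $\delta$. ∎

## 5 An Application to Rolling Dice

Suppose that the parties want to sample from a fixed distribution $P$ on a finite set. Kitaev's argument shows that for each outcome $k$, one of them can force $k$ with probability at least $\sqrt{P(k)}$. Aharon and Silman [1] approached this bound for fair dice using weak coin flipping. We can now do so efficiently.

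**Corollary 1.** *There is a protocol with $\mathrm{poly}(1/\varepsilon)$ rounds whose honest outcome has distribution $P$, and in which neither party can force any outcome $k$ with probability above $\sqrt{P(k)}+\varepsilon$.*

*Proof.* Go through the support of $P$ in order, and flip a coin with the appropriate conditional probability $p\in(0,1)$ to decide whether to stop. For this coin, use Theorem 1 at the strictly feasible point $\bar x=\bar y=(\sqrt p,\sqrt{1-p})$. The honest party starts each flip with fresh registers, so the guarantee holds conditionally on the earlier outcomes. Multiplying the guarantees gives $\sqrt{P(k)}+O(\varepsilon)$, and we rescale $\varepsilon$. ∎

## 6 Future Research Directions

Our proof gives a large exponent in Theorem 1, and we have not proved a matching lower bound. Do $\mathrm{polylog}(1/\varepsilon)$ rounds suffice? Can a finite protocol attain $1/\sqrt2$ exactly? Solving the semidefinite programs of Remark 1 on small grids may suggest answers.

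By Example 1, the constant in Theorem 1 must blow up as $(\bar x,\bar y)$ approaches the weak coin flipping point. It would be interesting to find the rate. Finally, weak coin flipping is also the subroutine behind optimal quantum bit commitment. We do not know whether that task has a strictly feasible formulation, and with it an efficient protocol.
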